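# Noise Thresholds of Pauli Channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much Pauli noise a channel can bear before its capacity vanishes. For every finite-dimensional channel, positivity of the quantum capacity and of the private capacity is shown to be equivalent to a Fisher-information inequality on some block of uses. This gives the exact threshold of every heralded mixture of one-Pauli channels and loss. For the depolarizing channel it raises the lower bound on the threshold from 0.21967 to 0.2213 for quantum communication and to 0.2436 for private communication. It also gives the exact error threshold, 16.24…%, of the six-state protocol with one-way classical post-processing.

## I. Introduction

A quantum memory or link is useful only while its noise stays below some threshold. For a classical binary symmetric channel the threshold is plain: something gets through unless the flip probability is one half. For qubits the threshold is harder to find, because errors of different kinds interfere and the environment keeps a record of them. Noise is not even always harmful, since a sender who randomizes her own bits can confuse the environment more than the receiver. Where, then, does the capacity end?

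Ting [1] looked for noise enhancement in the three one-Pauli channels. From a single use of each he found none in the coherent information, and reported that this quantity is never positive. That sign is incorrect (Sec. III A), and the capacity of a single one-Pauli channel has since been determined [2]. The question becomes difficult when several kinds of noise act together.

For the depolarizing channel with error probability $p$, the capacities vanish at $p\ge 1/4$ [3]. Lower bounds on the threshold stayed near 0.19 for a long time [4]. The best results we know are those of Ahmed *et al.* [5]. They extract a bosonic Gaussian channel from many uses of a qubit channel, and show that a single-mode Gaussian channel has positive quantum capacity unless it is antidegradable. (For the latter fact see also [6], and further proofs cited in [5] that we have not consulted.) They reach $p=0.2196699$ for the depolarizing channel and $0.1464466$ per error for the two-Pauli channel.

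For the six-state key distribution protocol with one-way post-processing, Kraus, Gisin and Renner [7] showed that added noise raises the tolerable bit error rate to 14.1%. They also gave a numerical upper bound slightly above 16.2%. Kern and Renes [8] reached 14.59%. More recently, Fisher-information comparisons have been used to study zero private capacity [9] and capacities assisted by symmetric side channels [10].

In this paper we prove that a Fisher-information advantage already gives positive *unassisted* capacity, for any channel and any block of uses. We then treat one-, two- and three-Pauli noise in turn.

## II. The Noisy Channel Model

A finite-dimensional channel $\mathcal N(\rho)=\sum_iA_i\rho A_i^\dagger$ comes from an isometry $V$ into a receiver $B$ and an environment $E$. The environment obtains $W=\mathcal N^c(\rho)$, with $W_{ij}=\mathrm{Tr}(A_i\rho A_j^\dagger)$. With $H$ the von Neumann entropy in nats, the coherent information is
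$$C(\rho,\mathcal N)=H(\mathcal N(\rho))-H(W).$$

We use the coding theorems [11] in the following form.

- The quantum capacity $Q$ is positive if and only if $C(\rho,\mathcal N^{\otimes n})>0$ for some $n$ and $\rho$.
- The private capacity $P$ is positive if and only if some input ensemble on some $n$ uses, with label $U$, has $H(U|B)<H(U|E)$.

For an ensemble of pure states, $H(U|E)-H(U|B)$ is the coherent information of the average state. One always has $P\ge Q$.

For a state $\tau$ with eigenvalues $\theta_i$, and an operator $X$ written in its eigenbasis, define
$$J(\tau,X)=\sum_{\theta_i+\theta_j>0}\frac{2|X_{ij}|^2}{\theta_i+\theta_j}.\tag{1}$$
In all our uses $X_{ij}=0$ when $\theta_i=\theta_j=0$. For Hermitian $X$ this is the usual quantum Fisher information, and the Cauchy–Schwarz inequality gives
$$J(\tau,X)=\max_{Y=Y^\dagger}\frac{(\mathrm{Tr}\,XY)^2}{\mathrm{Tr}\,\tau Y^2}.\tag{2}$$
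The maximum is attained at a solution $L$ of $L\tau+\tau L=2X$, and $\mathrm{Tr}\,XL=\mathrm{Tr}\,\tau L^2=J$. If $X=X_1+iX_2$ with $X_1,X_2$ Hermitian, then $J(\tau,X)=J(\tau,X_1)+J(\tau,X_2)$.

**Theorem 1.** Let $\mathcal N$ be a finite-dimensional channel, and write $\mathcal M=\mathcal N^{\otimes n}$.

(a) $Q(\mathcal N)>0$ if and only if, for some $n$ and some orthonormal inputs $\psi,\phi$,
$$J\big(\mathcal M(|\psi\rangle\langle\psi|),\ \mathcal M(|\psi\rangle\langle\phi|)\big)>1.\tag{3}$$

(b) $P(\mathcal N)>0$ if and only if, for some $n$, some positive definite state $\rho$ and some traceless Hermitian $X$,
$$J\big(\mathcal M(\rho),\mathcal M(X)\big)>J\big(\mathcal M^c(\rho),\mathcal M^c(X)\big).\tag{4}$$

The substance of the theorem is sufficiency. Our proof shares three ideas with [5]: a central limit, two codewords of growing Gaussian shape on opposite half-lines, and a comparison of two conditional entropies. What it adds is that $\psi$ may be entangled and $\rho$ may be mixed, in any dimension.

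### A. Necessity

Suppose $Q>0$. Then one qubit can be sent with arbitrarily small error by an isometric encoding [12] and a decoder $\mathcal D$. Let $\psi,\phi$ encode $|0\rangle,|1\rangle$. In (2), use the observables $\mathcal D^\dagger(\sigma_1)$ and $\mathcal D^\dagger(\sigma_2)$, which have norm at most one. They make the left side of (3) arbitrarily close to 2.

Suppose $P>0$. Then there are inputs $\rho_\pm$ that the receiver distinguishes almost perfectly and the environment hardly at all [11]. A small perturbation makes them positive definite. Put $\rho=(\rho_++\rho_-)/2$ and $X=(\rho_+-\rho_-)/2$. The left side of (4) is at least $\|\mathcal M(X)\|_1^2$, which is close to 1.

Any measurement on $E$ gives distributions $r_i\pm d_i$ with $|d_i|\le r_i$, so $\sum_i d_i^2/r_i\le\|\mathcal M^c(X)\|_1$. Measuring the maximizer in (2) shows that the right side of (4) obeys the same bound, and so is close to 0.

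### B. Two lemmas

From now on we use $k$ copies of $\mathcal M$. For an observable $Y$ on $B$, let $Y_k=k^{-1/2}\sum_{i=1}^kY^{(i)}$.

**Lemma 1.** Let $\omega_\pm\ge0$ be unnormalized inputs, with outputs $\omega^B_\pm$ and $\omega^E_\pm$. Assume that $P=0$, or that $Q=0$ and both inputs have rank at most one. For every real function $\gamma$ there is an operator $0\le T\le1$ on the environment such that
$$\mathrm{Tr}\,T\omega_-^E+\mathrm{Tr}\,(1-T)\omega_+^E\le\sum_\pm\mathrm{Tr}\,\omega_\pm^B\ln\big(1+e^{\mp\gamma(Y_k)}\big).\tag{5}$$

*Proof.* Both sides are homogeneous, so we may normalize $\omega_\pm$ to an ensemble with label $U=\pm$. The hypothesis gives $H(U|E)\le H(U|B)$. The least error probability $\epsilon$ of the environment obeys
$$\epsilon\le-\ln(1-\epsilon)=H_{\min}(U|E)\le H(U|E),$$
by [13]. Measuring $Y_k$, with outcome $y$, can only increase $H(U|B)$. The resulting entropy is at most the cross entropy of the guess $\Pr(\pm|y)=1/(1+e^{\mp\gamma(y)})$, which is the right side of (5). ∎

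We shall take $\gamma(y)=y^3$ and write $\ell_\pm(y)=\ln(1+e^{\mp y^3})$. Then
$$\ell_\pm(y)\le\ln2+|y|^3\ \text{ for all }y,\qquad \ell_\pm(y)\le e^{-|y|^3}\ \text{ for }\pm y\ge0.\tag{6}$$
When a limit $k\to\infty$ is needed, we first clip $\gamma$ to a bounded interval. The first bound in (6) lets us remove the clipping afterwards by dominated convergence.

The second lemma is a form of Hardy's uncertainty principle [14].

**Lemma 2.** Let $F$ be entire, with $|F(s)|\le C_0\exp[c(\mathrm{Re}\,s)^2-d(\mathrm{Im}\,s)^2]$ for some $c,d>0$. If $F$ is integrable on a real half-line, then $F\equiv0$.

*Proof.* By reflection we may take the half-line to be $(0,\infty)$. The entire function $G(s)=\int_0^1F(s+t)\,dt$ is bounded there. It obeys a bound of the same form, with $2c$ in place of $c$.

On the closed upper half-plane put $K(\zeta)=G(\sqrt\zeta)e^{2ic\zeta}$. This function has exponential type. It is bounded on the positive real and positive imaginary axes, and is $O(e^{-d|\zeta|})$ on the negative real axis. The Phragmén–Lindelöf theorem, applied in each quadrant, shows that $K$ is bounded.

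A bounded holomorphic function on the half-plane that is not identically zero satisfies $\int_{\mathbb R}\ln|K(\zeta)|\,(1+\zeta^2)^{-1}d\zeta>-\infty$ [15]. The decay on the negative axis violates this, so $G\equiv0$. Differentiating gives $F(s+1)=F(s)$, and integrability then forces $F\equiv0$. ∎

### C. Sufficiency for the private capacity

Assume (4), and suppose that $P=0$. Scale $X$ so that the left side of (4) is 1, and call the right side $j$. Fix $\kappa$ with $j<\kappa<1$. For a cutoff $\Lambda$ and large $k$, take
$$\omega_\pm=\int_{0<\pm t<\Lambda}e^{\kappa t^2/2}\,\big(\rho+tX/\sqrt k\big)^{\otimes k}dt.\tag{7}$$

*The receiver.* Let $Y$ be the operator $L$ for the receiver's outputs. In the state $\mathcal M(\rho)$ it has mean 0 and variance 1, and $\mathrm{Tr}\,\mathcal M(X)Y=1$. At fixed $t$, the outcome of $Y_k$ therefore converges in law to a normal variable of mean $t$ and variance 1.

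The integral
$$\iint e^{\kappa t^2/2-(y-t)^2/2}\,\ell_{\mathrm{sgn}\,t}(y)\,dy\,dt$$
is finite. Where $ty<0$, the exponent is at most $-(1-\kappa)t^2/2-y^2/2$. Where $ty>0$, the integral over $t$ is $e^{O(1+y^2)}$, and the second bound in (6) applies.

Hence, for each $\Lambda$, we can choose the clipping and then $k=k(\Lambda)\to\infty$ so that the right side of (5) is bounded independently of $\Lambda$. Let $T_\Lambda$ be the operator supplied by Lemma 1.

*The environment.* Write $\tau=\mathcal M^c(\rho)$ and $Z=\mathcal M^c(X)$. Since $\rho>0$, we may restrict $E$ to the support of $\tau$. For small real $u$, let $L$ belong to the pair $(\tau+uZ,Z)$. Its Fisher information $j(u)$ is continuous, with $j(0)=j$. Expanding in a real parameter $v$ gives
$$e^{-ivL/2}\big(\tau+(u+iv)Z\big)e^{-ivL/2}=\tau_u+v^2\Big(\tfrac12\{L,Z\}-\tfrac18\{L^2,\tau_u\}-\tfrac14L\tau_uL\Big)+O(|v|^3),$$
where $\tau_u=\tau+uZ$. The bracket is Hermitian with trace $j(u)/2$, and $\tau_u>0$. Therefore
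$$\|\tau+(u+iv)Z\|_1=1+j(u)v^2/2+O(|v|^3),$$
uniformly for small $u$.

It follows that the polynomials $f_\Lambda(t)=\mathrm{Tr}\,T_\Lambda(\tau+tZ/\sqrt k)^{\otimes k}$ are locally uniformly bounded on $\mathbb C$. By Montel's theorem a subsequence converges to an entire function $f$, and
$$|f(t)|,\ |1-f(t)|\le e^{j(\mathrm{Im}\,t)^2/2}.$$

By (5) and Fatou's lemma, $e^{\kappa t^2/2}f(t)$ is integrable on $t<0$, and $e^{\kappa t^2/2}(1-f(t))$ is integrable on $t>0$. Lemma 2 applies to both functions, with $d=(\kappa-j)/2$. It gives $f\equiv0$ and $f\equiv1$, a contradiction. Thus some ensemble (7) has $H(U|B)<H(U|E)$, which proves (b).

### D. Sufficiency for the quantum capacity

Assume (3), and suppose that $Q=0$. The codewords must now be pure.

*Three real vectors.* Let $V$ be the isometry of $\mathcal M$, and put $\Omega=V\psi$ and $f=V\phi$. Let $\Pi$ be the projection onto the real subspace $\{Y\Omega:Y=Y^\dagger\text{ on }B\}$, orthogonal for the inner product $\mathrm{Re}\langle\cdot,\cdot\rangle$. By (2), condition (3) says
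$$\alpha^2+\beta^2>1,\qquad\alpha=\|\Pi f\|,\quad\beta=\|\Pi(if)\|.$$
In particular $0<\alpha,\beta\le1$.

Choose the phase of $\phi$ so that $\mathrm{Re}\langle\Pi f,\Pi(if)\rangle=0$. This amounts to diagonalizing a real symmetric $2\times2$ matrix. Define observables $Y,R$ on $B$ and unit vectors $y,v$ by
$$y=Y\Omega=\Pi f/\alpha,\qquad iv=R\Omega=\Pi(if)/\beta.$$
Then $f,y,v$ are orthogonal to $\Omega$. Moreover $\langle y,f\rangle=\alpha$, $\langle v,f\rangle=\beta$, and $\langle y,v\rangle$ is real. Their real span $\mathcal E$ is thus a Euclidean space, in which
$$y\cdot v\ge\alpha\beta-\sqrt{(1-\alpha^2)(1-\beta^2)}>0.$$

*The central limit.* Let $\Omega_\infty(q)\propto e^{-|q|^2/4}$ be a unit vector in $L^2(\mathcal E)$. For $u\in\mathcal E+i\mathcal E$, with the dot product extended bilinearly, put
$$e_k(u)=(\Omega+u/\sqrt k)^{\otimes k},\qquad e(u)=e^{u\cdot q-u\cdot u/2}\,\Omega_\infty.$$
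The vectors $e(u)$ span a dense subspace, and
$$\langle e_k(u),e_k(u')\rangle\to e^{\langle u,u'\rangle}=\langle e(u),e(u')\rangle.\tag{8}$$
Expanding the one-copy inner products to order $1/k$ shows that, for real $s$ and in norm,
$$\begin{aligned}e^{isY_k}e_k(u)-e^{-s^2/2+is\,y\cdot u}\,e_k(u+isy)&\to0,\\ e^{isR_k}e_k(u)-e^{-s^2/2+s\,v\cdot u}\,e_k(u-sv)&\to0.\end{aligned}\tag{9}$$
On the vectors $e(u)$, these two rules are multiplication by $e^{isy\cdot q}$ and the translation $q\mapsto q+2sv$. Let $\mathcal T$ be the set of operators $0\le T\le1$ on $L^2(\mathcal E)$ that commute with both families.

We claim that all square-integrable vectors of the form $\xi_\pm=w_\pm(f\cdot q)\,\Omega_\infty$, and all bounded continuous $\gamma$, satisfy
$$\inf_{T\in\mathcal T}\big[\langle\xi_-,T\xi_-\rangle+\langle\xi_+,(1-T)\xi_+\rangle\big]\le\sum_\pm\int|\xi_\pm|^2\ln\big(1+e^{\mp\gamma(y\cdot q)}\big)dq.\tag{10}$$

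Both sides are norm continuous in $\xi_\pm$. It is therefore enough to treat finite sums $\sum_mc_me(t_mf)$ with $t_m$ real. The corresponding vector $\sum_mc_me_k(t_mf)$ is the image under $V^{\otimes k}$ of the pure input $\sum_mc_m(\psi+t_m\phi/\sqrt k)^{\otimes k}$. Lemma 1 then supplies operators $T_k$.

Take the limits of $\langle e_k(u),T_ke_k(u')\rangle$ along a free ultrafilter. By (8) they define an operator $0\le T\le1$. Each $T_k$ acts on the environment, so it commutes with $Y_k$ and $R_k$, and (9) gives $T\in\mathcal T$. By (9) and Lévy's continuity theorem, the right side of (5) converges to the right side of (10). This proves the claim.

Write $q=sv+z$ with $z\in y^\perp$, so that $s$ has the sign of $y\cdot q$. Modulations and translations act irreducibly on functions of $s$. Hence every $T\in\mathcal T$ has the form $1\otimes T'$, with $T'$ acting on $L^2(y^\perp)$.

*The codewords.* Since $\alpha^2+\beta^2>1$, we can choose $\kappa$ with
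$$\kappa(1-\alpha^2)<1<\kappa\beta^2.$$
Put $S(q)=|q|^2-\kappa(f\cdot q)^2$, so that $S(v)<0$. On the cone $\Gamma=\{q:(f\cdot q)(y\cdot q)\le0\}$ we have
$$|f\cdot q|\le|(f-\alpha y)\cdot q|\le\sqrt{1-\alpha^2}\,|q|.$$
So $S(q)\ge\delta|q|^2$ on $\Gamma$ for some $\delta>0$. In particular this holds on $y^\perp$.

Consequently $h_s(z)=e^{-S(sv+z)/4}$ is an entire function of $s$ with values in $L^2(y^\perp)$. A Gaussian integration gives constants $C_0,c$ such that
$$\|h_s\|^2=C_0\exp\big[c(\mathrm{Re}\,s)^2-\tfrac12(\kappa\beta^2-1)(\mathrm{Im}\,s)^2\big].\tag{11}$$

Apply (10) to $\xi_\pm=e^{-S/4}\,\mathbf 1\{0<\pm f\cdot q<\Lambda\}$, and remove the clipping from $\gamma(y)=y^3$. The right side is bounded independently of $\Lambda$. On $\Gamma$ this follows from $S\ge\delta|q|^2$ and the first bound in (6). Off $\Gamma$ it follows from (11) and the second bound.

Choose nearly optimal operators $T'_\Lambda$, and pass to a weakly convergent subsequence with limit $T'$. For real $s$, let $h_{s,\pm}$ be the part of $h_s$ on which $\pm f\cdot q>0$. The slices of $\xi_\pm$ converge to $h_{s,\pm}$ in norm, so Fatou's lemma gives
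$$\int\big[\langle h_{s,-},T'h_{s,-}\rangle+\langle h_{s,+},(1-T')h_{s,+}\rangle\big]ds<\infty.$$

For $s<0$, the function $h_{s,+}$ is supported in $\Gamma$, so $\int_{s<0}\|h_{s,+}\|^2ds<\infty$. We also have
$$\langle h_s,T'h_s\rangle\le2\langle h_{s,-},T'h_{s,-}\rangle+2\|h_{s,+}\|^2.$$
The entire function $\langle h_{\bar s},T'h_s\rangle$ is therefore integrable on $s<0$. By (11) and Lemma 2 it vanishes identically. The same argument on $s>0$ shows that $\langle h_{\bar s},(1-T')h_s\rangle$ vanishes. For real $s$ the sum of the two is $\|h_s\|^2>0$, a contradiction. Theorem 1 is proved. ∎

## III. Pauli Channels

A Pauli channel has $A_i=\sqrt{p_i}\,\sigma_i$ for $i=0,\dots,3$, with $\sigma_0=I$. It sends the Bloch vector $\vec a$ to
$$\vec b=(\lambda_1a_1,\lambda_2a_2,\lambda_3a_3),\qquad\lambda_i=2(p_0+p_i)-1.$$
With $n=1$, $\psi=|0\rangle$ and $\phi=|1\rangle$, condition (3) reads $\lambda_1^2+\lambda_2^2>1$. This reproduces the thresholds of [5] quoted in Sec. I.

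For condition (4), take $\rho=I/2$ and $X=\sigma_1/2$. The receiver's Fisher information is $\lambda_1^2$. The matrix $W$ is $\mathrm{diag}(p_0,p_1,p_2,p_3)$. The only nonzero entries of $\mathcal N^c(X)$ join the indices $0,1$ and the indices $2,3$, with moduli $\sqrt{p_0p_1}$ and $\sqrt{p_2p_3}$. The environment's Fisher information is thus
$$j=\frac{4p_0p_1}{p_0+p_1}+\frac{4p_2p_3}{p_2+p_3}.$$
For $|\lambda_1|<1$, the condition $\lambda_1^2>j$ becomes
$$\lambda_1^2+\lambda_2^2+\frac{(\lambda_3-\lambda_1\lambda_2)^2}{1-\lambda_1^2}>1.\tag{12}$$
The last term is the gain over the condition $\lambda_1^2+\lambda_2^2>1$.

**Theorem 2.** Let $|\lambda_1|<1$. If (12) holds, then $P>0$. Moreover, suppose that the sender transmits uniformly random $\sigma_1$ eigenstates and the receiver measures $\sigma_1$. One-way classical post-processing then yields a positive rate of key secret from the environment if and only if (12) holds.

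*Proof.* The first statement is Theorem 1(b). Here the states (7) are mixtures of strings of $\sigma_1$ eigenstates, and the receiver in Sec. II C only counts $\sigma_1$ outcomes. That proof therefore gives a positive-rate private code for the classical inputs and outputs.

To run this code on a uniformly random string, the sender announces the positions at which the string differs from her codeword, and the receiver flips those outcomes. Flipping an input conjugates $W$ by the fixed unitary $\mathrm{diag}(1,-1,1,-1)$. The environment thus learns exactly what it would have learned from the codeword itself.

Conversely, suppose $j\ge\lambda_1^2$. Let the environment measure each use in the basis $(|0\rangle\pm|1\rangle)/\sqrt2$, $(|2\rangle\pm i|3\rangle)/\sqrt2$. It obtains one of two binary symmetric channels and knows which. Their probabilities are $w_1=p_0+p_1$ and $w_2=p_2+p_3$. Their correlation coefficients are $m_1=2\sqrt{p_0p_1}/w_1$ and $m_2=2\sqrt{p_2p_3}/w_2$, so that $\sum_iw_im_i^2=j$.

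Let the input sign have mean $a$, and let $B'$ and $E'$ be the two measured outputs. The function $t\mapsto t/(1-a^2t)$ is convex and increasing, so
$$\frac{d^2}{da^2}\big[H(E')-H(B')\big]=\frac{\lambda_1^2}{1-a^2\lambda_1^2}-\sum_i\frac{w_im_i^2}{1-a^2m_i^2}\le0.$$
This is the known extremal property of the binary symmetric channel [16]. Concavity gives $I(U;E')\ge I(U;B')$ for every input ensemble. The one-way key capacity is the maximum of $I(U;B'|U')-I(U;E'|U')$ over auxiliary variables $U,U'$ generated from the sender's bit [17]. It is therefore zero. ∎

### A. One-Pauli channels

The $\sigma_3$ channel $\mathcal Z$ has $A_0=\sqrt x\,I$ and $A_1=\sqrt{1-x}\,\sigma_3$. Put $\lambda=2x-1$ and $\mu=\sqrt{1-\lambda^2}$. Then $\vec b=(\lambda a_1,\lambda a_2,a_3)$, while $W$ has Bloch vector $(\mu a_3,0,\lambda)$.

The squared length of the second vector exceeds that of the first by $\lambda^2(1-|\vec a|^2)$. Hence $C\ge0$, and $C>0$ for every mixed input when $x\ne1/2$. The $\sigma_1$ and $\sigma_2$ channels are rotations of $\mathcal Z$. In particular all three have entanglement fidelity $x+(1-x)a_i^2$, and the exception for $\sigma_2$ in [1] is a sign error.

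Now let the noise vary from use to use. With probability $\pi_r$ the qubit meets a one-Pauli channel of retention rate $x_r$, about an arbitrary axis that depends on $r$. With probability $\varepsilon=1-\sum_r\pi_r$ it is lost. There are finitely many cases, and the receiver is told which one occurred.

**Theorem 3.** For this channel,
$$Q>0\iff P>0\iff\sum_r\pi_r(2x_r-1)^2>\varepsilon.\tag{13}$$

With a single value of $r$ this is the dephrasure channel [18], whose positive region is recorded as known in [5]. Equation (13) allows any mixture of axes and strengths, and shows that the axes do not affect the threshold.

*Proof.* Choose a pure input whose Bloch vector lies on none of the axes. For a mixed qubit output with Bloch vector $\vec b$ and $X=\vec d\cdot\vec\sigma/2$, Eq. (1) gives
$$J=|\vec d|^2+\frac{(\vec b\cdot\vec d)^2}{1-|\vec b|^2}.$$
The left side of (3) is the sum of this expression over the images of any two orthonormal tangents to the input sphere.

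For $\mathcal Z$ with $\vec a=(\sin\vartheta,0,\cos\vartheta)$, these images are $(0,\lambda,0)$ and $(\lambda\cos\vartheta,0,-\sin\vartheta)$. They contribute $\lambda^2$ and 1. A unitary branch contributes $2=1+\lambda^2$ as well, and loss contributes 0. Heralded branches add, so the left side of (3) is
$$1-\varepsilon+\sum_r\pi_r\lambda_r^2.$$
The last condition in (13) therefore implies $Q>0$, and hence $P>0$.

For the converse we use two results from Zhu and Wang [19].

1. Let $\mathcal B,\mathcal F$ be channels with the same input. Suppose that a linear, adjoint-preserving map from observables of $\mathcal B$ to observables of $\mathcal F$ preserves means and does not increase variances, for all inputs and with any reference system attached. Then $D_{\mathcal B}\le D_{\mathcal F}$. Here $D_{\mathcal B}$ is the relative entropy between the outputs of $\mathrm{id}\otimes\mathcal B$ on any two states of finite relative entropy.
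2. If this inequality holds with $\mathcal F=\mathcal B^c$, then $P(\mathcal B)=0$.

For $\lambda\ne0$, take
$$\mathcal B=\frac{\mathcal Z\oplus\lambda^2\,\mathrm{Tr}}{1+\lambda^2},\qquad\mathcal F=\frac{\mathcal Z^c\oplus\lambda^2\,\mathrm{id}}{1+\lambda^2}.$$
The map first discards the off-diagonal blocks of an observable, which cannot increase its variance. It then sends the identity to the identity, and
$$0\oplus1\mapsto\lambda\sigma_3\oplus0,\qquad\sigma_3\oplus0\mapsto\mu\sigma_1\oplus\sigma_3,\qquad\sigma_i\oplus0\mapsto0\oplus\sigma_i/\lambda\quad(i=1,2).$$

Pull these observables back to the input, omitting the factor $1/(1+\lambda^2)$. On both sides they give $\lambda^2I$, $\sigma_3$ and $\lambda\sigma_i$. Their products also agree on both sides:

- The square of the first gives $\lambda^2I$, and its products with the other three give 0.
- The square of the second gives $I$.
- The products $\sigma_i\sigma_{i'}$ with $i,i'\in\{1,2\}$ are reproduced unchanged.
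- The products $\sigma_3\sigma_i$ and $\sigma_i\sigma_3$ are multiplied by $\lambda$.

First and second moments therefore agree with any reference attached. Result 1 gives
$$D_{\mathcal Z}-D_{\mathcal Z^c}\le\lambda^2\,(D_{\mathrm{id}}-D_{\mathrm{Tr}}).$$
This also holds at $\lambda=0$, where the two outputs are unitarily equivalent, and by rotation it holds for every axis. Summing over the branches, we obtain
$$D_{\mathcal N}-D_{\mathcal N^c}\le\Big(\sum_r\pi_r\lambda_r^2-\varepsilon\Big)(D_{\mathrm{id}}-D_{\mathrm{Tr}}).$$
The last factor is nonnegative by data processing. If the last condition in (13) fails, result 2 gives $P=0$. ∎

### B. Two-Pauli channel

This channel has probabilities $(1-2p,p,p,0)$, with $p<1/2$. Hence $\lambda_1=1-2p$ and $j=4p(1-2p)/(1-p)$. The condition $\lambda_1^2>j$ reduces to $2p^2-7p+1>0$, and so
$$P>0\quad\text{for}\quad p<\frac{7-\sqrt{41}}4=0.14921\ldots\tag{14}$$
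The bound that follows from [5] is $0.14645$.

### C. Depolarizing channel

This channel has probabilities $(1-p,p/3,p/3,p/3)$, and $\vec b=\eta\vec a$ with $\eta=1-4p/3$. For $0\le\eta<1$, condition (12) reduces to $\eta^3+3\eta^2-\eta-1>0$. In terms of the bit error rate $e=2p/3$, this says that $e<e_*$, where
$$1-8e_*+12e_*^2-4e_*^3=0,\qquad e_*=0.16243\ldots$$
Hence
$$P>0\quad\text{for}\quad p<\tfrac32e_*=0.24365\ldots\tag{15}$$

In the six-state protocol with error rate $e$ in all three bases, the symmetrized collective attack is this channel, with the eavesdropper holding the environment [7]. By Theorem 2, $e_*$ is the exact asymptotic threshold of that protocol under one-way classical post-processing.

For the quantum capacity we apply (3) to three uses, with
$$\psi=\frac{|100\rangle+|010\rangle+|001\rangle}{\sqrt3},\qquad\phi=\frac{|011\rangle+|101\rangle+|110\rangle}{\sqrt3}.$$
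Put $r=(1+\eta)/2$, $s=(1-\eta)/2$ and $u=rs$, so that $\eta^2=1-4u$. One use sends $|0\rangle\langle0|$ to $\mathrm{diag}(r,s)$, sends $|1\rangle\langle1|$ to $\mathrm{diag}(s,r)$, and multiplies $|0\rangle\langle1|$ by $\eta$.

Index the strings of weight 1 and 2 by the position of their minority bit. Let $M$ be the $3\times3$ matrix with zeros on the diagonal and ones elsewhere. The output of $|\psi\rangle\langle\psi|$ is block diagonal in the weight, with blocks
$$ru,\qquad\frac r3\big[(r^2+2s^2)I+\eta^2M\big],\qquad\frac s3\big[(s^2+2r^2)I+\eta^2M\big],\qquad su.$$
The output $X$ of $|\psi\rangle\langle\phi|$ has three nonzero blocks. Their row and column weights are $(0,1)$, $(1,2)$ and $(2,3)$, and they equal
$$\frac{2\eta u}3(1,1,1),\qquad\frac\eta3\big[\eta^2I+(1-2u)M\big],\qquad\frac{2\eta u}3(1,1,1)^T.$$

Along the vector $(1,1,1)$ the matrix $M$ equals 2. The output eigenvalues in this sector are
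$$\theta_0=ru,\quad\theta_1=\frac r3(r^2+2s^2+2\eta^2),\quad\theta_2=\frac s3(s^2+2r^2+2\eta^2),\quad\theta_3=su.$$
The matrix elements are $X_{01}=X_{23}=2\eta u/\sqrt3$ and $X_{12}=\eta(3-8u)/3$. One finds $\theta_1+\theta_2=1-3u$. The numbers $\theta_0+\theta_1$ and $\theta_2+\theta_3$ have sum $1-2u$ and product $u(12-55u+64u^2)/9$.

Along each of the two remaining directions $M$ equals $-1$. There the eigenvalues of weight 1 and weight 2 add up to $u$, and the matrix element between them is $-2\eta u/3$.

Equation (1) now gives
$$J=2\eta^2\left[\frac{(3-8u)^2}{9(1-3u)}+\frac{8u}9+\frac{12u(1-2u)}{12-55u+64u^2}\right].\tag{16}$$
The threshold of [5] is $\eta^2=1/2$, that is, $u=1/8$. At that point
$$J=\frac{32}{45}+\frac19+\frac9{49}=\frac{2218}{2205}>1.$$
At $\eta^2=0.4968$, that is, $u=0.1258$ and $p=0.22136\ldots$, we still have
$$J>0.9936\,(0.70929+0.11182+0.18539)>1.$$
A less noisy depolarizing channel can simulate this one by post-processing. Theorem 1(a) therefore gives
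$$Q>0\quad\text{for}\quad p\le0.2213.\tag{17}$$

## IV. Conclusion

Whether a channel has positive quantum or private capacity is decided by Fisher information on blocks of uses. For heralded one-Pauli noise a single use settles the matter. Each branch counts through $(2x-1)^2$ whatever its axis, so moving a retention rate towards $1/2$ never creates capacity.

For two- and three-Pauli noise, the private codes (7) are built from the sender's own noise, since each transmitted bit is an almost fair coin. These codes reach the exact one-way threshold of the six-state protocol. Equation (17) shows that the Gaussian boundary of [5] is not the quantum threshold of the depolarizing channel.

The proofs establish positivity and give no numerical rates. Theorem 1 places no bound on the block length, and we have not improved the quantum threshold of the two-Pauli channel. The quantum and private thresholds of the depolarizing channel remain undetermined, within $[0.2213,\,0.25]$ and $[0.2436,\,0.25]$ respectively.
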